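# Tautological Brill–Noether classes in every rank, and Abel–Jacobi correspondences

Claude

*Autonomous unpublished manuscript*

**Abstract.** Molcho proved that pullbacks of Brill–Noether classes along Abel–Jacobi sections are tautological on $\overline{\mathcal M}_{g,n}$. We extend this theorem to vector bundles of every rank. In rank one we extend it to pullback and pushforward of all tautological classes along all Abel–Jacobi maps between products of compactified Jacobians. We deduce that the graded tautological Chow groups of a fine compactified Jacobian do not depend on the degree or the stability condition, and that the Fourier transform preserves them. This answers a question of Bae, Maulik, Shen and Yin.

## 1. Introduction

We work over $\mathbb C$, with rational Chow groups. Let $g,n\ge1$ and $B=\overline{\mathcal M}_{g,n}$. A rational map $\rho$ between smooth proper Deligne–Mumford stacks induces maps $\rho^*$ and $\rho_*$ through the closure of its graph.

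### 1.1 Previous results

Let $p:\bar J^\theta\to B$ be the compactified Jacobian of a generic stability condition $\theta$ [KP]. For $A=(k;a_1,\dots,a_n)$ of the right degree, the line bundle $\omega^k(\sum a_ix_i)$ defines a rational section $\mathrm{aj}_A$ of $p$.

- Molcho [Mo] proved that $\mathrm{aj}_A^*w\in R^*(B)$ for every Brill–Noether class $w$, as conjectured in [PRvZ]. His method is logarithmic. Logarithmic tautological rings were developed further in [PRSS].
- Bae–Molcho–Pixton [BMP, Theorem 1.1(c)] proved that $p_*$ sends products of divisor classes into $R^*(B)$. They also announced an extension to all tautological classes on the logarithmic Picard group.
- Bae–Feusi–Iribar López–Molcho [BFIM] treated abelian fibrations of torus rank at most one. There, the Fourier transform and the projections between fibre powers preserve tautological rings. The prototype is Beauville's theorem for one smooth curve [Be].
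- The cohomology groups of $\bar J^\theta$ are independent of the degree and of $\theta$ [MSV, PPSW]. So is the associated graded ring for the perverse filtration [BMSY, Theorem 0.7]. In [BMSY, §0.6.4] it is asked whether this isomorphism respects tautological subrings. On Chow groups, the Fourier transform gives an isomorphism that does not preserve the grading [BMP].

### 1.2 Higher rank

Let $\phi$ be a $\mathbb Q$-line bundle on the universal curve over $B$. Write $\phi_v$ for its degree on a component $v$ of a stable curve $\bar C$. For a sheaf $F$ on $\bar C$ put
$$\phi(F)=\sum_v\phi_v\operatorname{rk}_vF.$$
Fix $r\ge1$ such that $\chi=r\deg\phi$ is an integer. Let $F$ be torsion-free, of rank $r$ on each component, with $\chi(F)=\chi$. It is *semistable* if $\chi(F')\le\phi(F')$ for all $0\ne F'\subsetneq F$, and *stable* if these inequalities are strict. Call $\phi$ *generic* if semistability implies stability.

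Generic conditions exist whenever $\gcd(r,\chi)=1$. Take
$$\phi=\tfrac{\chi}{r}x_1+\epsilon\bigl(\omega_{\log}-(2g-2+n)x_1\bigr),\qquad 0<\epsilon\ll1 .$$
Then $\phi(F')$ is an integer only if the ranks of $F'$ are all $0$ or all $r$.

A *stable Gieseker bundle* (compare [NS, Sch]) is a rank $r$ bundle $E$ on a semistable pointed curve, with stabilization $c:C\to\bar C$, such that:

- $c^*c_*E\to E$ is surjective;
- $E$ has positive degree on every contracted component;
- $c_*E$ is torsion-free and stable.

Let $\mathcal U$ be their moduli stack and $\bar U$ its rigidification by scalars. For generic $\phi$, $\bar U$ is a smooth proper Deligne–Mumford stack, with a map $p:\bar U\to B$. For $r=1$ these are the stacks $\bar J^\theta$, with $\phi=\theta-\frac12\omega$.

For $s\ge\max(1,\chi)$, the virtual class of the Brill–Noether locus $\{h^0(E)\ge s\}$ is
$$w_s=\det\bigl(c_{s-\chi+j-i}(-R\pi_*E)\bigr)_{1\le i,j\le s}.$$
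This Thom–Porteous class is unchanged by twisting $E$ with a line bundle from the base, so it descends to $\bar U$. Let $S_A\subset\bar U$ be the closure of the locus where $C$ is smooth and $\det E\cong\omega^k(\sum a_ix_i)$. Tautological rings are defined in §2.

**Theorem A.** *For every rank $r$ and every generic $\phi$,*
$$p_*R^*(\bar U)\subset R^*(B).$$
*The classes $w_s$ and $[S_A]$ lie in $R^*(\bar U)$. Hence, for all $\alpha\in R^*(\bar U)$,*
$$p_*\bigl(\alpha\cdot w_s\cdot[S_A]\bigr)\in R^*(\overline{\mathcal M}_{g,n}).$$

For $r=1$, $S_A$ is the closure of the Abel–Jacobi section and $p_*(w_s\cdot[S_A])=\mathrm{aj}_A^*w_s$. Thus Molcho's theorem is the case $r=1$, $\alpha=1$.

### 1.3 All Abel–Jacobi maps

Let $J_N^{\mathbf d}$ parametrize smooth $N$-pointed genus $g$ curves, $N\ge1$, with line bundles $L_1,\dots,L_m$ of degrees $\mathbf d$, trivialized at $x_1$. We allow $m=0$.

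An *Abel–Jacobi map* $J_N^{\mathbf d}\to J_{N'}^{\mathbf d'}$ retains $N'$ of the markings, in any order, and sets
$$L'_l=\omega^{k_l}\Bigl(\sum_i a_{li}x_i\Bigr)\otimes\bigotimes_jL_j^{b_{lj}},\qquad k_l,a_{li},b_{lj}\in\mathbb Z,$$
normalized at the first retained marking. In §4 we define smooth *standard compactifications* of $J_N^{\mathbf d}$. They include $\overline{\mathcal M}_{g,N}$, every $\bar J^\theta$, and natural resolutions of all fibre products of the $\bar J^\theta$.

**Theorem B.** *Every Abel–Jacobi map $\rho:X\dashrightarrow Y$ between standard compactifications satisfies*
$$\rho^*R^*(Y)\subset R^*(X),\qquad \rho_*R^*(X)\subset R^*(Y).$$
*More generally, let $W$ be a smooth log modification of $X$. Let $f_i:W\to X_i$, $0\le i\le s$, be morphisms to standard compactifications that extend Abel–Jacobi maps. Let $\alpha_i\in R^*(X_i)$, and let $\beta$ be a product of tautological divisors and piecewise polynomial classes on $W$. Then*
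$$f_{0*}\bigl(\beta\cdot f_1^*\alpha_1\cdots f_s^*\alpha_s\bigr)\in R^*(X_0).$$

This covers multiplication maps, Pontryagin products, Abel maps and wall-crossing maps over all stable curves. Molcho's theorem is the pullback statement for $\rho=\mathrm{aj}_A$ and the class $w_s$.

**Theorem C.** *Let $X_i=\bar J^{\theta_i}$, with $\theta_i$ generic of degree $d_i$. Let $\tau_{ij}:X_i\dashrightarrow X_j$ send $L$ to $L((d_j-d_i)x_1)$.*

1. *We have $\tau_{23*}\tau_{12*}=\tau_{13*}$. The map $\tau_{12*}$ is a graded $\mathrm{CH}^*(B)$-linear isomorphism of Chow groups, and it restricts to an isomorphism $R^*(X_1)\cong R^*(X_2)$.*
2. *The ring isomorphism $\operatorname{Gr}^PH^*(X_1)\cong\operatorname{Gr}^PH^*(X_2)$ of [BMSY] identifies the tautological subrings $\operatorname{Gr}^PRH^*(X_i)$.*
3. *The Fourier transform of [BMP] and its inverse preserve tautological Chow rings.*

To my knowledge, Theorem A for $r\ge2$, Theorem B beyond the cases listed in §1.1, and Theorem C are new. I claim no novelty for the rank one pushforward to $B$, which was announced in [BMP]. The proofs use no result of [Mo].

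## 2. Tautological classes and cited results

Let $\mathfrak B$ be the stack of prestable pointed curves with vector bundles $E_1,\dots,E_m$ of fixed ranks. It is smooth over the stack of prestable curves.

A *graph* $\Gamma$ means a prestable graph together with a degree for each $E_j$ at each vertex. It defines a finite boundary map $j_\Gamma:\mathfrak B_\Gamma\to\mathfrak B$. Each vertex $v$ gives a curve $\pi_v:\mathcal C_v\to\mathfrak B_\Gamma$. A *decoration* is a monomial in the classes
$$\psi_h,\qquad h^*\mathrm{ch}_b(E_j),\qquad \pi_{v*}\Bigl(c_1(\omega_{\log})^a\prod_l\mathrm{ch}_{b_l}(E_{j_l})\Bigr),$$
where $h$ runs over half-edges and legs.

For $X$ of finite type and smooth over $\mathfrak B$, let $R^*(X)$ be the span of the pullbacks of the classes $[\Gamma,\gamma]=j_{\Gamma*}\gamma$. This is the usual definition for $B$ [GP2] and for line bundles [BHPSS]. The excess intersection formula for boundary maps [GP2, Appendix A] makes it a ring. Mumford's Grothendieck–Riemann–Roch calculation shows that it contains $\mathrm{ch}(R\pi_*E_j)$.

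A class on $\bar U$ is tautological if its pullback to $\mathcal U$ is.

For a smooth Deligne–Mumford stack $W$ with normal crossings boundary, $\mathrm{PP}(W)$ denotes the ring of piecewise polynomial classes. It is spanned by strata decorated with polynomials in their normal Chern roots. A *log modification* is a map induced by a subdivision of the cone stack. Each is dominated by an iterated blowup of smooth strata.

We use the following results.

**(F1)** [BHPSS] In the Picard stack of prestable curves, consider the locus where $C$ is smooth and $L\cong\mathcal O(\sum a_ix_i)$. The class of its closure is given by Pixton's formula, and so is tautological.

**(F2)** [MPS, §5] Pushforward along an iterated blowup of strata preserves $\mathrm{PP}$. Every class in $\mathrm{PP}(W)$ pulls back, on some such blowup, to a polynomial in boundary divisors.

**(F3)** [HMOP] For a pointed log curve over a log smooth base, a line bundle over the interior extends uniquely to a section of the logarithmic Picard group $\mathrm{LogPic}$. Moreover, $\bar J^\theta\to\mathrm{LogPic}^d$ is a log modification; see [HMPPS, §4] and [BMP, §2].

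**(F4)** [Ki] Let a connected reductive group $G$ act linearly on a projective space $\mathbb P$, with $\mathbb P^s\neq\emptyset$. There is a smooth $G$-variety $Y\to\mathbb P^{ss}$, an isomorphism over $\mathbb P^s$, such that $[Y/G]$ is a proper Deligne–Mumford stack.

## 3. Proof of Theorem A

We express $\bar U$ as a GIT quotient of a space of stable maps to a Grassmannian. Virtual localization controls equivariant pushforwards from that space, and a Künneth argument transfers the result to the quotient.

For a fixed smooth curve, maps to Grassmannians were used to study intersections on moduli of bundles by Marian and Oprea [MO]. The stability estimates below follow the pattern of Le Potier and Simpson [HL, §4.4].

### 3.1 The quotient

Twisting by $\omega_{\log}^{k}$ replaces $\phi$ by $\phi+k\,\omega_{\log}$ and preserves tautological rings. Adding a class from $B$ to $\phi$ does not change stability. To prove the first assertion of Theorem A we may therefore assume that
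$$\phi\text{ is ample, and }\phi_v>g+1\text{ on every component of every stable curve.}\tag{1}$$

Let $V=\mathbb C^\chi$ and $G=\mathrm{SL}(V)$. Let $\mathrm{Gr}$ be the Grassmannian of rank $r$ quotients of $V$. Put
$$K=\overline{\mathcal M}_{g,n}\bigl(\mathrm{Gr},\chi+r(g-1)\bigr),\qquad \mu:K\to B.$$
A point $x\in K$ is a map $f:C\to\mathrm{Gr}$, equivalently a quotient $V\otimes\mathcal O_C\to E$. Let $c:C\to\bar C$ be the stabilization. For a subspace $V'\subset V$, let $F_{V'}\subset c_*E$ be the subsheaf it generates.

Whenever $E$ is generated by sections locally over $\bar C$, we have $R^1c_*E=0$, because $R^1c_*\mathcal O_C=0$. We repeatedly use Serre duality: $H^1(F)\neq0$ gives a nonzero map $F\to\omega_{\bar C}$. Its kernel has smaller rank than $F$ on some component, and $h^0(\omega_{\bar C})=g$.

**Lemma 3.1.** *Every stable Gieseker bundle is globally generated and has $H^1=0$. For $x\in K$ the following are equivalent.*

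- (a) *$\dim V'\le\phi(F_{V'})$ for all $V'\subset V$.*
- (b) *$\dim V'<\phi(F_{V'})$ for all $0\ne V'\subsetneq V$.*
- (c) *$E$ is a stable Gieseker bundle and $V\to H^0(E)$ is an isomorphism.*

*Proof.* Let $F$ be stable, and let $F_1\subset F$ have colength at most one. Suppose $F_1\to\omega_{\bar C}$ is nonzero, with kernel $F'$ and image $Q$. By (1), $\chi(F')\le\phi(F')<\chi-g-1$. Hence $h^0(Q)\ge\chi(Q)>g$, which is impossible.

So $H^1(F_1)=0$ for all such $F_1$. It follows that $H^1(F)=0$ and that $F$ is globally generated. Taking $F=c_*E$ gives the first assertion.

(b)⇒(a) is clear, since $\phi(F_V)=\chi$.

(a)⇒(c). Let $F_0$ be $F_V$ modulo torsion. The kernel of $V\to H^0(F_0)$ generates a torsion sheaf, so it vanishes by (a).

Suppose $F_0\to\omega_{\bar C}$ is nonzero, and let $V'$ be the kernel of $V\to H^0(\omega_{\bar C})$. Then $\dim V'\ge\chi-g>\phi(F_{V'})$, contradicting (a). So $H^1(F_0)=0$. Since $c_*E/F_V$ has finite length,
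$$\chi\le h^0(F_0)=\chi(F_0)\le\chi(F_V)\le\chi(c_*E)=\chi.$$
Thus $F=c_*E$ is torsion-free and $V=H^0(F)$.

For $F'\subset F$ take $V'=H^0(F')$. Then
$$\chi(F')\le\dim V'\le\phi(F_{V'})\le\phi(F').$$
So $F$ is semistable, and stable by genericity.

Stability of $f$ gives $E$ positive degree on each smooth rational component with fewer than three special points. If such a component had only one special point, $E$ would have a nonzero section on it vanishing at that node. Extension by zero would give a torsion section of $F$. Hence $C$ is semistable, and (c) holds.

(c)⇒(b). We show that $h^0(F')<\phi(F')$ for $0\ne F'\subsetneq F=c_*E$, by induction on $\sum_v\operatorname{rk}_vF'$. If $H^1(F')=0$, this is stability. Otherwise let $F''$ be the kernel of a nonzero map $F'\to\omega_{\bar C}$. Then
$$h^0(F')\le h^0(F'')+g\le\phi(F'')+g<\phi(F').$$
This gives (b) when $F_{V'}\ne F$. When $F_{V'}=F$, we have $\dim V'<\chi=\phi(F)$. ∎

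Let $K^\circ\subset K$ be the locus where these conditions hold. It is the frame bundle of $\pi_*E$ over $\mathcal U$, so
$$\mathcal U=[K^\circ/\mathrm{GL}(V)],\qquad \bar U=[K^\circ/\mathrm{PGL}(V)].$$

**Lemma 3.2.** *There is a $G$-equivariant morphism $\iota:K\to\mathbb P$ to a projective space with a linear action, embedding the coarse space of $K$, such that*
$$\iota^{-1}(\mathbb P^{ss})=\iota^{-1}(\mathbb P^s)=K^\circ .$$

*Proof.* Consider the Deligne pairing $\mathcal N=\langle\det E,c^*\phi\rangle$, a $G$-linearized $\mathbb Q$-line bundle on $K$. It is nef, because its degree on a complete curve is the intersection number of two nef classes on a surface.

Let $\mathcal H$ be the ample bundle constructed in [FP, §4.3]. It is built from determinants of direct images of products of powers of $\omega_{\log}$ and $\det E$, so it is $G$-linearized. Thus $\mathcal N+\epsilon\mathcal H$ is ample for rational $\epsilon>0$.

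Let $\lambda$ be a nontrivial one-parameter subgroup of $G$, with weights $a_1<\dots<a_t$ on $V$. Let $V_i$ be the sum of the first $i$ weight spaces, and put $\|\lambda\|=a_t-a_1$. We claim that the Hilbert–Mumford weight is
$$\mathrm{wt}^{\mathcal N}(x,\lambda)=\sum_{i<t}(a_{i+1}-a_i)\bigl(\phi(F_{V_i})-\dim V_i\bigr).\tag{2}$$

After replacing $\lambda$ by a multiple, its orbit map extends to an equivariant map $\mathbb A^1\to K$. The stabilization of this family is $\bar C\times\mathbb A^1$. The contraction $c$ is an isomorphism over $O\times\mathbb A^1$ for some dense open $O\subset\bar C$.

Choose $M$ so that $M\phi$ is a line bundle, very ample on all fibres. Take a general divisor $D$ of $M\phi|_{\bar C}$. It is reduced and contained in $O$. On $\mathbb A^1$ there is then an equivariant isomorphism
$$\mathcal N^{M}\cong\bigotimes_{y\in D}\mathrm{ev}_y^*\mathcal O_{\mathrm{Gr}}(1).$$
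The weight of $\mathcal O_{\mathrm{Gr}}(1)$ at the quotient $V\to E_y$ is
$$\sum_{i<t}(a_{i+1}-a_i)\Bigl(\dim\operatorname{im}(V_i\to E_y)-\frac r\chi\dim V_i\Bigr);$$
see [HL, §4.4]. For a general point $y$ of the component $v$, the image has dimension $\operatorname{rk}_vF_{V_i}$. The divisor $D$ has $M\phi_v$ points on $v$, and $M\chi/r$ points in total. Summing over $D$ proves (2).

Each number $\phi(F_{V'})-\dim V'$ lies in $\frac1M\mathbb Z$. If $x\in K^\circ$, condition (b) gives $\mathrm{wt}^{\mathcal N}(x,\lambda)\ge\|\lambda\|/M$ for every $\lambda$. If $x\notin K^\circ$, a subspace violating (a) gives a two-step $\lambda$ with $\mathrm{wt}^{\mathcal N}(x,\lambda)\le-\|\lambda\|/M$.

A power of $\mathcal H$ embeds the coarse space in the projectivization of a finite-dimensional representation. Hence $|\mathrm{wt}^{\mathcal H}(x,\lambda)|\le M'\|\lambda\|$ for a constant $M'$. For $\epsilon<1/(MM')$, the Hilbert–Mumford criterion shows that a multiple of $\mathcal N+\epsilon\mathcal H$ defines the required map. ∎

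In particular $K^\circ$ is open, and $\bar U$ is proper and Deligne–Mumford. It is smooth because $\mathfrak B$ is.

### 3.2 Equivariant pushforwards

Write $\Lambda=\mathrm{CH}_G^*(\mathrm{pt})$. Let $z$ denote the equivariant hyperplane class of $\mathbb P$, and also its pullback to $K$.

For a graph $\Gamma$, put $K_\Gamma=K\times_{\mathfrak B}\mathfrak B_\Gamma$. It is the fibre product, over one copy of $\mathrm{Gr}$ for each edge, of the stable map spaces of the vertices. It carries the usual virtual class. For a decoration $\gamma$ put
$$\zeta=j_{\Gamma*}\bigl(\gamma\cap[K_\Gamma]^{\mathrm{vir}}\bigr)\in\mathrm{CH}^G_*(K).$$
On $K^\circ$ we have $H^1(f^*T_{\mathrm{Gr}})=0$, since $f^*T_{\mathrm{Gr}}$ is a quotient of $V^\vee\otimes E$. So $\zeta$ restricts on $[K^\circ/G]$ to the pullback of $[\Gamma,\gamma]$.

**Lemma 3.3.** *For all $i\ge0$, $\ \mu_*(z^i\zeta)\in R^*(B)\otimes\Lambda$.*

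*Proof.* Apply virtual localization [GP1] on $K_\Gamma$, for a maximal torus of $G$ with equivariant parameters $\mathbf t$. The torus has finitely many fixed points and one-dimensional orbits on $\mathrm{Gr}$. The standard description of the fixed loci gives the following.

- Each fixed component has a finite étale cover by a product $M$ of moduli spaces of stable curves.
- The inverse Euler class of its virtual normal bundle is a polynomial in $\psi$ and Hodge classes over $\mathbb Q(\mathbf t)$. The matching conditions at the edges of $\Gamma$ contribute only tangent weights of $\mathrm{Gr}$.
- The map $M\to B$ is a composite of projections, forgetful maps and gluing maps.

The curve over $M$ consists of the universal curves of the factors and of constant families of rational curves. On the former, $E$ is a constant torus representation. Hence $\gamma$ restricts to a polynomial in $\psi$ classes, $\kappa$ classes and $\mathbf t$.

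The class $z$ restricts to a divisor class plus a weight, and every divisor class on $M$ is tautological.

Thus $\mu_*(z^i\zeta)\in R^*(B)\otimes\mathbb Q(\mathbf t)$. This class also lies in $\mathrm{CH}_G^*(B)=\mathrm{CH}^*(B)\otimes\Lambda$. Since $\Lambda\subset\mathbb Q(\mathbf t)$, the intersection of these two spaces is $R^*(B)\otimes\Lambda$. ∎

### 3.3 Passing to the quotient

We may assume $K^\circ\ne\emptyset$. By the projective bundle formula,
$$\eta:=(\mu,\iota)_*\zeta=\sum_{j=0}^{\dim\mathbb P}b_jz^j\in\mathrm{CH}_G^*(B\times\mathbb P),\qquad b_j\in\mathrm{CH}^*(B)\otimes\Lambda .$$
The matrix $\bigl(\int_{\mathbb P}z^{i+j}\bigr)_{0\le i,j\le\dim\mathbb P}$ has ones on the antidiagonal and zeros above it. It is therefore invertible over $\Lambda$. Lemma 3.3 now gives $b_j\in R^*(B)\otimes\Lambda$, so
$$\eta\in R^*(B)\otimes\mathrm{CH}_G^*(\mathbb P).\tag{3}$$

Take $Y\to\mathbb P^{ss}$ as in (F4). By Lemma 3.2, $K\times_{\mathbb P}Y=K^\circ$. Moreover, $Y\to\mathbb P$ is an isomorphism over the open set $\mathbb P^s$, which contains $\iota(K^\circ)$. Hence the pullback of $\eta$ to $B\times[Y/G]$ is the pushforward of $\zeta|_{[K^\circ/G]}$.

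By (3), this class lies in $R^*(B)\otimes\mathrm{CH}^*([Y/G])$. Since $[Y/G]$ is proper, we may integrate over it. We conclude that $\zeta|_{[K^\circ/G]}$ pushes forward into $R^*(B)$.

The map $[K^\circ/G]\to\bar U$ is a gerbe with finite band, so it is proper of nonzero degree. Every class in $R^*(\bar U)$ pulls back to a linear combination of classes $\zeta|_{[K^\circ/G]}$. This proves $p_*R^*(\bar U)\subset R^*(B)$.

Now drop assumption (1). The class $w_s$ is tautological by §2. The map $E\mapsto\det E\otimes\omega^{-k}$ from $\mathcal U$ to the Picard stack is smooth: both stacks are smooth over the stack of curves, and the trace $H^1(\mathcal End\,E)\to H^1(\mathcal O_C)$ is surjective. Smooth pullback commutes with closure, so $[S_A]$ is the pullback of the class in (F1). Decorated strata classes pull back to sums of decorated strata classes, so $[S_A]$ is tautological. Theorem A follows. ∎

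## 4. Proof of Theorem B

### 4.1 Standard compactifications and models

Choose $1\le n\le N$ and generic stability conditions $\theta_1,\dots,\theta_m$ over $B=\overline{\mathcal M}_{g,n}$. Regard $\bar J^{\theta_j}$ as parametrizing line bundles on quasistable curves.

The *standard compactification* $X_N$ parametrizes prestable $N$-pointed curves $C$ with line bundles $L_1,\dots,L_m$, trivialized at $x_1$, subject to two conditions:

- each $(C,x_1,\dots,x_n,L_j)$ is pulled back from an object of $\bar J^{\theta_j}$ along a contraction $C\to C_j$ of rational trees;
- every smooth rational component on which all $L_j$ are trivial has at least three special points.

Both conditions depend only on the graph and persist under edge contraction, so they are open. Hence $X_N$ is smooth with normal crossings boundary, and each boundary stack $X_\Gamma$ is irreducible or empty. The normal line of an edge $(h,h')$ has first Chern class $-\psi_h-\psi_{h'}$. It follows that $\mathrm{PP}(X_N)\subset R^*(X_N)$.

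Knudsen's contraction and stabilization identify $X_{N+1}\to X_N$ with the universal curve. The map
$$X_N\to\bar J^{\theta_1}\times_B\cdots\times_B\bar J^{\theta_m}\times_B\overline{\mathcal M}_{g,N}\tag{4}$$
is a log modification. For $N=n$, it is the subdivision that orders, on each edge of the tropical curve, the points where the $C_j$ subdivide that edge. The general case follows by induction, because
$$X_{N+1}\to X_N\times_{\overline{\mathcal M}_{g,N}}\overline{\mathcal M}_{g,N+1}$$
is a subdivision of log curves. In particular, $X_N$ is proper and Deligne–Mumford.

A *model* of $J_N^{\mathbf d}$ is a smooth log modification of a standard compactification. An *Abel–Jacobi morphism* between models is a morphism extending an Abel–Jacobi map. Such extensions are unique, since the source is normal and the target is separated. The morphism is *forgetful* if it only forgets the last $k\ge0$ markings.

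**Lemma 4.1.** *Every Abel–Jacobi map $W\dashrightarrow W'$ between models extends to a morphism on an iterated blowup of strata of $W$.*

*Proof.* The map from $W$ to the relevant moduli space of stable curves is already a morphism. By (F3), after a log modification, $W$ maps to the fibre product (4) associated with $W'$. The model $W'$ is a log modification of that product. Pull this modification back and dominate the result by an iterated blowup. ∎

A *tautological divisor* on a model is a divisor class whose restriction to the interior lies in the span of the classes
$$\pi_*(ab),\qquad a,b\in\{c_1(\omega),\,[x_i],\,c_1(L_j)\}.$$
Boundary divisors are included. Bilinearity shows that Abel–Jacobi pullback preserves tautological divisors.

Let $\mathsf D(W)$ be the ring they generate. Put
$$\mathsf T(W)=\sum_{q:W'\to W\text{ forgetful}}q_*\mathsf D(W').$$
By the projection formula, $\mathsf T(W)$ is a $\mathsf D(W)$-module. By definition, forgetful pushforward preserves $\mathsf T$.

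### 4.2 Divisors generate under forgetful pushforward

In rank one the decorations are monomials in
$$\psi_h,\qquad \xi_{h,j}=h^*c_1(L_j),\qquad\kappa_{a,\mathbf b}(v)=\pi_{v*}\Bigl(c_1(\omega_{\log})^a\prod_jc_1(L_j)^{b_j}\Bigr).$$
Consider a nonempty boundary stack $X_{\Gamma'}$ of $X_{N+1}$, with the last leg at a vertex $v$. There are two cases.

**(I)** The vertex $v$ is trivalent, of genus zero, with all degrees zero. Erasing it gives a graph $\Gamma$ and an isomorphism $X_{\Gamma'}\cong X_\Gamma$. The $\psi$ classes at $v$ vanish. The $\xi$ classes at $v$ equal those at the corresponding node or marking of $\Gamma$. The $\kappa$ classes at $v$ are polynomials in these $\xi$ classes.

**(II)** Otherwise, deleting the leg gives a graph $\Gamma$, and $X_{\Gamma'}\to X_\Gamma$ is the curve $\pi_v$. On it, $\psi_{N+1}=c_1(\omega_{\log})$ and $\xi_{N+1,j}=c_1(L_j)$. For each other half-edge or leg $h$ at $v$, let $\Delta_h$ be the corresponding section. The usual comparison formulas are
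$$\psi_h=\pi_v^*\psi_h+\Delta_h,\qquad \kappa_{a,\mathbf b}(v)=\pi_v^*\kappa_{a,\mathbf b}(v)+\psi_{N+1}^{a-1}\xi_{N+1}^{\mathbf b},\tag{5}$$
where the last term is omitted if $a=0$. All other decorations are pulled back from $X_\Gamma$.

Write $\pi_k:X_{N+k}\to X_N$ for the forgetful map.

**Lemma 4.2.** *We have $\pi_{k*}R^*(X_{N+k})\subset R^*(X_N)$. Moreover, $R^*(X_N)$ is spanned by classes $\pi_{k*}(P\beta)$ with $k\ge0$, $P\in\mathrm{PP}(X_{N+k})$ and $\beta\in\mathsf D(X_{N+k})$.*

*Proof.* For the first assertion take $k=1$. Case (I) is immediate. In case (II), expand using (5). Terms without any $\Delta_h$ push forward to a decoration times a $\kappa$ class. Terms containing $\Delta_h$ are computed on that section, where $\Delta_h=-\psi_h$, $c_1(\omega_{\log})=0$ and $c_1(L_j)=\xi_{h,j}$.

For the second assertion, induct on the number of $\kappa$ factors, simultaneously for all $N$. Let $\Gamma'$ be $\Gamma$ with a new leg at $v$. Then
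$$[\Gamma,\kappa_{a,\mathbf b}(v)\gamma]=\pi_{1*}\,j_{\Gamma'*}\bigl(\psi_{N+1}^a\xi_{N+1}^{\mathbf b}\,\pi_v^*\gamma\bigr).$$
By (5), the class under $\pi_{1*}$ is a sum of decorated strata classes with fewer $\kappa$ factors. Here the terms containing $\Delta_h$ belong to graphs with one more edge.

Suppose there are no $\kappa$ factors. Insert into every edge a trivalent rational vertex of degree zero, carrying a new leg. By (I), the new boundary stack maps isomorphically onto the old one.

Each $\psi_h$ on an old edge becomes minus the first Chern class of the normal line of a new edge. Each $\xi_{h,j}$ on an old edge becomes a $\xi$ class at a new leg. The classes at legs are restrictions of global tautological divisors. So the class has the form $\pi_{k*}(P\beta)$. ∎

**Proposition 4.3.** *For a standard compactification, $\mathsf T(X_N)=R^*(X_N)$.*

*Proof.* Lemma 4.2 and the second part of (F2) give $R^*(X_N)\subset\mathsf T(X_N)$.

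Conversely, consider $q_*\beta$, with $q:W\to X_N$ forgetting $k$ markings and $\beta\in\mathsf D(W)$. Pulling $\beta$ back along a birational morphism of models does not change its pushforward. By Lemma 4.1 we may thus assume that $q=\pi_k\circ b$, where $b:W\to X_{N+k}$ is an iterated blowup.

By excision, each tautological divisor on $W$ is a class in $b^*R^1(X_{N+k})$ plus a combination of boundary divisors. The projection formula and (F2) give $b_*\beta\in R^*(X_{N+k})$. Now apply Lemma 4.2. ∎

### 4.3 Pullback

**Proposition 4.4.** *Let $f:W\to X_N$ be an Abel–Jacobi morphism from a model to a standard compactification. Then $f^*R^*(X_N)\cdot\mathsf T(W)\subset\mathsf T(W)$.*

*Proof.* We have $f^*\alpha\cdot q_*\beta=q_*\bigl((fq)^*\alpha\cdot\beta\bigr)$. So it suffices to prove $f^*\alpha\in\mathsf T(W)$ for all such $f$ and all $\alpha\in R^*(X_N)$. By Lemma 4.2, take $\alpha=\pi_{k*}(P\beta)$.

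Let $W$ be a model of $J_{N'}^{\mathbf d'}$, and put $Y=W\times_{X_N}X_{N+k}$. This stack is flat over $W$, with smooth connected fibres over the interior. So it is integral. It contains $J_{N'+k}^{\mathbf d'}$ as a dense open substack, and both projections restrict there to Abel–Jacobi maps.

By Lemma 4.1, there is a model $W'$ of $J_{N'+k}^{\mathbf d'}$ on which the projections extend to a forgetful morphism $q:W'\to W$ and a morphism $f':W'\to X_{N+k}$. We may require $f'$ to factor through a blowup on which $P$ becomes a polynomial in boundary divisors. Then $f'^*(P\beta)\in\mathsf D(W')$.

The induced map $W'\to Y$ is proper and birational. Since $\pi_k$ is flat and proper, base change and the projection formula give
$$f^*\alpha=q_*f'^*(P\beta)\in\mathsf T(W).\qquad\text{∎}$$

### 4.4 Pushforward

**Proposition 4.5.** *Every Abel–Jacobi morphism of models $f:W\to W'$ satisfies $f_*\mathsf T(W)\subset\mathsf T(W')$.*

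*Proof. Step 1: translations.* A *translation* tensors each $L_j$ with a bundle of the form $\omega^k(\sum a_ix_i)$. Suppose $f$ is a translation $\tau$ followed by a forgetful map. Precomposing with a forgetful map preserves this form, so it suffices to treat $\beta\in\mathsf D(W)$.

Extend $\tau^{-1}$ to a birational morphism of models $u:W''\to W$. Then $fu$ is forgetful, and $f_*\beta=(fu)_*u^*\beta\in\mathsf T(W')$.

*Step 2: removing the line bundles from the source.* Let $f$ be arbitrary. Abel–Jacobi maps are closed under composition, so again it suffices to treat $\beta\in\mathsf D(W)$. Consider the Abel–Jacobi map
$$\mathcal M_{g,N+gm}\to J_N^{\mathbf d},\qquad L_j=\mathcal O\bigl(y_{j1}+\dots+y_{jg}+(d_j-g)x_1\bigr),$$
where the $y_{ji}$ are the new markings. By Jacobi inversion it is dominant and generically finite.

Extend it to a morphism of models $u$ with target $W$. Then $\beta=(\deg u)^{-1}u_*u^*\beta$. Replacing $f$ by $fu$, we may assume that $W$ is a model of some $\mathcal M_{g,N}$.

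*Step 3: the zero section.* After relabelling the markings, $f$ factors on the interior as
$$\mathcal M_{g,N}\xrightarrow{\,e\,}J_N^{\mathbf 0}\xrightarrow{\,\tau\,}J_N^{\mathbf d'}\xrightarrow{\,q\,}J_{N'}^{\mathbf d'},$$
with $e$ the zero section, $\tau$ a translation and $q$ forgetful.

Let $X$ be the standard compactification of $J_N^{\mathbf 0}$ defined by small generic perturbations of the zero stability condition on $\overline{\mathcal M}_{g,N}$. Then $e$ extends to a closed section of $X\to\overline{\mathcal M}_{g,N}$. Near this section, $X$ is a fibre power of the smooth group scheme of multidegree zero line bundles. So $[e]$ is the product of the pullbacks of the zero sections of the factors. By (F1), $[e]\in R^*(X)$.

By Lemma 4.1, choose a smooth log modification $b:Z\to X$ with two morphisms: $u:Z\to W$ extending the projection, and $f':Z\to W'$ extending $q\tau$.

Near $e$, the boundary of $X$ is pulled back from the base. Hence $\Sigma=b^{-1}(e)$ is a log modification of $\overline{\mathcal M}_{g,N}$. In particular it is normal, integral and of the expected dimension, so $[\Sigma]=b^*[e]$. The map $u|_\Sigma$ is birational, and $f'|_\Sigma=f\circ u|_\Sigma$. Therefore
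$$f_*\beta=f'_*\bigl(b^*[e]\cdot u^*\beta\bigr).$$
The class in parentheses lies in $\mathsf T(Z)$ by Proposition 4.4. Step 1 finishes the proof. ∎

Expressing a graph as a pullback of the zero section is also the method used for multiplication maps in [BFIM].

*Proof of Theorem B.* By (F2), after blowing up $W$ we may assume $\beta\in\mathsf D(W)$. Repeated use of Proposition 4.4 puts $\beta\prod_i f_i^*\alpha_i$ in $\mathsf T(W)$. Propositions 4.5 and 4.3 put its pushforward in the tautological ring of the target.

For the assertions about $\rho$, resolve it by Lemma 4.1, and take $s=1$ and $\beta=1$. ∎

## 5. Proof of Theorem C

Here $X_i=\bar J^{\theta_i}$, with projection $p_i:X_i\to B$.

**Part 1.** Let $Z_{ij}\subset X_i\times_BX_j$ be the closure of the graph of $\tau_{ij}$. We prove
$$[Z_{23}]\circ[Z_{12}]=[Z_{13}].\tag{6}$$
The left side is defined by refined intersection over the smooth stack $X_2$. It is a class of dimension $\dim B+g$ on the image $Z$ of $Z_{12}\times_{X_2}Z_{23}$ in $X_1\times_BX_3$.

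Over the open locus of irreducible curves, every rank one torsion-free sheaf of the given degree is stable. The $\tau_{ij}$ are isomorphisms there, so the two sides of (6) agree over this locus. It suffices to show that the rest of $Z$ has dimension less than $\dim B+g$.

Let $C$ be a stable curve with $v$ components and $\delta$ nodes, and put $b=\delta-v+1$. Let $\tilde C$ be its normalization. For a rank one torsion-free sheaf $F$, let $\nu(F)\in\operatorname{Pic}(\tilde C)$ be its pullback modulo torsion.

The fibres of $\nu$ have dimension at most $b$. Indeed, fix the set of nodes where $F$ is not locally free. The remaining gluing data form a torsor under a torus of dimension at most $b$.

Let $\Lambda_C\subset\operatorname{Pic}(\tilde C)$ be the countable subgroup generated by $x_1$ and the preimages of the nodes. We claim that
$$(F_i,F_j)\in Z_{ij}\quad\Longrightarrow\quad\nu(F_j)-\nu(F_i)\in\Lambda_C .$$
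Realize the pair as a limit over a discrete valuation ring with smooth generic fibre. The sheaves correspond to line bundles on two quasistable models. Pull both back to a common regular semistable model. There they differ by a multiple of $x_1$ and a vertical divisor. The special fibre is reduced and principal, so a vertical divisor restricts on each normalized component to a class supported at the nodes. This proves the claim.

Thus a fibre of $Z\to X_1$ above $C$ is covered by countably many constructible sets of dimension at most $b$. As $\mathbb C$ is uncountable, it has dimension at most $b$. Since $p_1$ is flat of relative dimension $g$, the part of $Z$ over the stratum of $C$ has dimension at most
$$(\dim B-\delta)+g+b=\dim B+g-(v-1).$$
This is less than $\dim B+g$ when $v\ge2$, which proves (6).

Taking $X_3=X_1$ shows that $\tau_{12*}$ and $\tau_{21*}$ are mutually inverse, on both Chow groups and cohomology. They preserve degree and are linear over classes from $B$. By Theorem B, both preserve tautological rings.

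**Part 2.** Resolve $\tau_{12}$ by a smooth model. Pullback to the model followed by Gysin pushforward gives a morphism $Rp_{1*}\mathbb Q\to Rp_{2*}\mathbb Q$ that induces $\tau_{12*}$. So $\tau_{12*}$ preserves the perverse filtration, and so does its inverse. By Part 1, $\operatorname{Gr}\tau_{12*}$ identifies the spaces $\operatorname{Gr}^PRH^*(X_i)$.

It remains to compare this map with the isomorphism of [BMSY], which is induced by multiplicative isomorphisms of perverse cohomology sheaves. By the full support theorem [MSV], these sheaves are the intermediate extensions of the local systems $\bigwedge^kR^1p_{i*}\mathbb Q$ on $\mathcal M_{g,n}$. So both isomorphisms are determined by their restrictions to $\mathcal M_{g,n}$.

Both restrictions are multiplicative. The local system $R^1$ is absolutely irreducible, since its monodromy is $\mathrm{Sp}_{2g}(\mathbb Z)$. Hence the two maps differ by a nonzero scalar $c$ on $R^1$, and by $c^k$ on $\operatorname{Gr}^P_k$. They therefore have the same image on each graded piece of the tautological subring.

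**Part 3.** By [BMP, Theorem 1.2 and §1.7], the Fourier transform is the isomorphism $\mathrm{CH}^*(X_1)\to\mathrm{CH}^*(X_2)$ with kernel
$$f_*\bigl(\mathrm{td}(T_W-T_{X_1}-T_{X_2}+T_B)\cdot\mathrm{ch}(\tilde{\mathcal P})\bigr).$$
Here $f:W\to X_1\times_BX_2$ is a smooth log modification, and pullbacks are suppressed. The line bundle $\tilde{\mathcal P}$ extends the Poincaré bundle. On the interior its first Chern class is $\pm\pi_*(c_1(L_1)c_1(L_2))$, so it is a tautological divisor.

Since $f$ is log étale, the corresponding combination of log tangent bundles vanishes in K-theory. For a smooth $Y$ with normal crossings boundary, $T_Y/T_Y^{\log}$ is the pushforward of the normal bundle of the normalized boundary. By Grothendieck–Riemann–Roch, its Chern character lies in $\mathrm{PP}(Y)$.

By (F2), the Todd factor is therefore a polynomial in boundary divisors on a sufficiently fine model dominating $W$. Theorem B shows that the Fourier transform maps $R^*(X_1)$ into $R^*(X_2)$.

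These spaces are finite-dimensional, because only finitely many graphs occur and each has finitely many decorations in each degree, up to scalars. They have equal dimension by Part 1. The Fourier transform is injective, so it maps $R^*(X_1)$ onto $R^*(X_2)$. Hence its inverse also preserves tautological rings. ∎
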